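\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\spr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

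\begin{document}

\title[One-sided and two-sided random potentials]{Localization at large disorder for one-sided random potentials, and its failure for two-sided ones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Z^d$ whose potential is a continuous function of infinitely many coordinates of a random field. If these coordinates lie in a cone and the potential has no heavy conditional atoms, we prove Anderson localization and dynamical localization at all energies for large disorder. We assume no analyticity, monotonicity, density, independence, or rate of decay of correlations. In particular, potentials generated by the doubling map are covered in every dimension. The cone condition cannot be omitted: we construct a potential with exponentially decaying correlations and a bounded density for which dynamical localization fails at arbitrarily large disorder.
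\end{abstract}

\maketitle

\section{Introduction}

Anderson predicted in \cite{And} that a strong random potential traps a quantum particle. For independent potentials with a regular distribution this was confirmed by the \emph{multi-scale analysis} of Fr\"ohlich and Spencer \cite{FS}, see also \cite{vDK89,GK}, and by the \emph{fractional moments} of Aizenman and Molchanov \cite{AM}. Both methods start from an a priori bound, such as a \emph{Wegner estimate}, obtained by averaging over the potential at one site. They extend to correlated potentials whose value at a site keeps a regular distribution when all other values are fixed \cite{vDK91,AM}.

This property is easily lost for potentials $V(x)=f(T_x\omega)$ which sample a random field $\omega$. Kr\"uger \cite{Kr}, building on Bourgain's use of Cartan's lemma \cite{B09}, proved localization at large disorder when $f$ is analytic, depends exponentially weakly on distant coordinates, and the $\omega_n$ are independent with a bounded density. For linear $f$ there are further results by Elgart, Shamis, and Sodin \cite{ESS} and by Leonhardt, Peyerimhoff, Tautenhahn, and Veseli\'c \cite{LPTV}, again for regular $\omega_n$. Kr\"uger asked how far analyticity and exponential decay can be weakened. He also pointed out that the example behind his hypothesis, the doubling map, is not covered by it, because it is driven by Bernoulli variables. For general $f$ with exponentially decaying correlations he obtained localization only by assuming a Wegner estimate.

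Bernoulli variables in dimension $d\ge2$ were first treated by Bourgain \cite{B04}, for a positive exponentially decaying single-site potential at the spectral edge; see \cite{LSZ} for an extension. The method was developed by Bourgain and Kenig \cite{BK}, Ding and Smart \cite{DS}, Li and Zhang \cite{LZ}, and Li, Liu, and Zhang \cite{LLZ}. Imbrie \cite{Imb} treated large disorder for independent potentials with many equally likely values. In all these works the operator is monotone in each variable. Results on the doubling map, among them \cite{CSp,BS,ADZ,Zh,PWP}, use transfer matrices and concern $d=1$.

\bigskip

In this paper I show that the answer to Kr\"uger's questions depends on the geometry of $f$. If $f$ is \emph{one-sided}, that is, depends only on coordinates in a cone, then analyticity, the density, the exponential decay, and even the independence of the $\omega_n$ can all be dropped. If $f$ is two-sided, then exponential decay of correlations and a bounded density do not imply dynamical localization, however large the disorder.

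The positive result is proved by sweeping a hyperplane through a box and counting the approximate solutions which have survived so far. Suppose that during one step this number falls neither for $\omega$ nor after resampling one variable $\omega_z$. Then the two potentials $V$ and $V^z$ have nearly equal approximate solutions $u$ and $u'$, and Green's identity makes $\sum (V^z-V)uu'$ negligible. The terms of this sum have both signs. The main point is to find a site $z$ whose own term outweighs all others. We obtain it by maximizing $|u|$ against a weight built from a first passage percolation in which unsuitable sites are crossed at no cost.

Several ingredients are borrowed. Proving the Wegner estimate inside the induction is due to Bourgain \cite{B04,B09}. Removing resonances one at a time, by an influential site in each new layer, is close to Imbrie's scheme \cite{Imb}. That lattice solutions cannot decay too fast was exploited by Craig and Simon \cite{CS} and is the cone property of \cite{LZ}. The path counting in Section~\ref{sec:passage} is familiar from greedy lattice animals \cite{CGGK}.

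\section{Statement of the results}

We write $|x|$ for the $\ell^1$ norm on $\Z^d$, $B_r(x)=\{y:|y-x|\le r\}$, and $B_r=B_r(0)$. The standard basis of $\ell^2(\Z^d)$ is $\{e_x\}$. The operators are
\be
 H_{\lam,\omega}=\Delta+\lam V_\omega,\qquad \Delta u(x)=\sum_{|y-x|=1}u(y).
\ee

I start with two examples. Let $\omega\in\{0,1\}^{\Z^d}$ have a translation invariant law such that the conditional probability of $\omega_0=1$, given all other coordinates, lies in $[a,1-a]$ for some $a>0$. Independent coin tosses are allowed, and so are the translation invariant Ising states at any positive temperature. The first example is the \emph{doubling map potential}
\be\label{eq:doubling}
 V_\omega(x)=g\Big(\sum_{j\ge1}2^{-j}\omega_{x+(j,0,\dots,0)}\Big),
\ee
where $g:[0,1]\to\R$ is continuous and takes no value more than $M$ times. The second is the \emph{alloy-type potential}
\be\label{eq:alloy}
 V_\omega(x)=\sum_{n_1,\dots,n_d\ge0}\varphi(n)\,\omega_{x+n}.
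\ee
Here $\varphi$ is summable and has arbitrary signs, and we assume that there are sites $n^{(j)}$, $j\geq1$, in this orthant with $|n^{(j)}|\le Mj$ and $0<|\varphi(n^{(j+1)})|\le\frac12|\varphi(n^{(j)})|$.

\begin{theorem}\label{thm:examples}
 For the potentials \eqref{eq:doubling} and \eqref{eq:alloy}, in any dimension, $H_{\lam,\omega}$ is localized for all sufficiently large $\lam$.
\end{theorem}

The word has the following meaning. Let $\mathcal N(E)=\EE\spr{e_0}{\chi_{(-\infty,E]}(H_{\lam,\omega})e_0}$ be the integrated density of states, and put $\kappa=1/(300d)$.

\begin{definition}\label{def:loc}
 We call $H_{\lam,\omega}$ localized if the following hold with constants $C,m>0$, which may depend on $\lam$.
 \begin{enumerate}
  \item Almost surely the spectrum is pure point, and every eigenfunction obeys $|\psi(n)|\le C_\psi\E^{-m|n|}$.
  \item For all $x,y$ we have $\EE\sup_{t\in\R}|\spr{e_y}{\E^{-\I tH_{\lam,\omega}}e_x}|\le C\exp(-|x-y|^\kappa)$.
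  \item For $E\in\R$ and $0<\eps<1$ we have $\mathcal N(E+\eps)-\mathcal N(E-\eps)\le C\exp(-|\log\eps|^\kappa)$.
 \end{enumerate}
\end{definition}

Property (ii) implies dynamical localization in the sense of \cite{Kr}: almost surely
\be\label{eq:moment}
 \sup_{t\in\R}\sum_n(1+|n|)^p|\spr{e_n}{\E^{-\I tH_{\lam,\omega}}e_x}|^2<\infty
\ee
for all $x$ and $p$.

We turn to the general setting. Let $\Omega_0\subseteq\R$ be a Borel set, $\PP$ a translation invariant probability measure on $\Omega_0^{\Z^d}$, and
$$
 V_\omega(x)=f(T_x\omega),\qquad (T_x\omega)_n=\omega_{x+n},
$$
with $f$ bounded and measurable. Denote by $\cF(\Xi)$ the $\sigma$-algebra generated by $\omega_n$, $n\in\Xi$. Given a probability measure $\mu$ on $\Omega_0$, let $\omega'$ have law $\mu^{\otimes\Z^d}$ and be independent of $\omega$. We write $\omega^z$ for $\omega$ with the coordinate $\omega_z$ replaced by $\omega'_z$. Finally,
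$$
 \var_rf=\sup\{|f(\omega)-f(\tilde\omega)|:\ \omega_n=\tilde\omega_n\text{ for }n\in B_r\}.
$$

\begin{hypothesis}\label{hyp}
 The following hold.
 \begin{enumerate}
  \item There are $\mu$ and $A\ge1$ with $A^{-1}\PP(\cE)\le\PP(\omega^0\in\cE)\le A\,\PP(\cE)$ for all events $\cE$.
  \item $\var_rf\to0$ as $r\to\infty$.
  \item For infinitely many $r$ there is $\delta>0$ such that for every $E\in\R$, almost surely,
  \be\label{eq:atoms}
   \PP\big(|f-E|\le\delta\ \big|\ \cF(B_r^c)\big)\le r^{-4000d^3}.
  \ee
 \end{enumerate}
\end{hypothesis}

Condition (i) holds for all product measures, and for Gibbs states of absolutely summable bounded interactions. It does not imply mixing. Condition (iii) only excludes heavy atoms, and the conditional law in \eqref{eq:atoms} may be purely atomic. If $\PP$ is a product measure and $\PP(|f-E|\le\eps)\le F\eps^\alpha$ for all $E$ and $\eps$, then the left side of \eqref{eq:atoms} is at most $F(\delta+\var_rf)^\alpha$. So Hypothesis~\ref{hyp} is much weaker than Hypothesis~2.5 of \cite{Kr}, which asks for such a H\"older bound and for exponential decay of $\var_rf$.

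\begin{definition}
 The function $f$ is one-sided if it depends only on the coordinates in a set $S\subseteq\Z^d$ on which $\xi(n)\ge|n|-C$ for some linear form $\xi$ and some constant $C$.
\end{definition}

A ray or an orthant is such a set. The two main results are as follows.

\begin{theorem}\label{thm:A}
 Assume Hypothesis~\ref{hyp} and that $f$ is one-sided. Then $H_{\lam,\omega}$ is localized for all sufficiently large $\lam$.
\end{theorem}

\begin{theorem}\label{thm:B}
 Let $d\ge1$ and let the $\omega_n$ be independent and uniform on $[0,1]$. There are a function $f$ with values in $[0,2]$ and a sequence $\lam_k\to\infty$ such that
 \begin{enumerate}
  \item $\var_rf\le16\cdot2^{-r}$;
  \item the distribution of $f$ has a density bounded by $6$;
  \item for every $k$, almost surely there is a site $x$ such that \eqref{eq:moment} fails for $\lam=\lam_k$ and all $p>d$.
 \end{enumerate}
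\end{theorem}

This $f$ satisfies Hypothesis~\ref{hyp} and, after rescaling, Hypothesis~2.5 of \cite{Kr}. Hence one-sidedness cannot be omitted from Theorem~\ref{thm:A}, and the Wegner estimate cannot be omitted from Theorem~2.6 of \cite{Kr}.

Section~\ref{sec:scheme} describes the induction. Sections~\ref{sec:prob} and~\ref{sec:decay} contain its more classical parts. Sections~\ref{sec:count} to~\ref{sec:remove} replace the Wegner estimate, and Section~\ref{sec:step} closes the induction. Localization is derived in Section~\ref{sec:loc}, and Theorem~\ref{thm:B} is proved in Section~\ref{sec:counter}. The appendices treat the initial scales, the density of states, and the examples.

\section{Comments and open problems}

The reason for the dichotomy is that a two-sided $f$ lets the potential at a resonant site compensate the effect of its whole environment on an eigenvalue. A one-sided $f$ cannot react to the variables on one side, and their effect survives. A similar contrast is known for continuous cocycles: positive Lyapunov exponents are unstable over invertible maps unless the cocycle is uniformly hyperbolic \cite{Bo}, but they can be stable over expanding maps \cite{VY}.

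Theorem~\ref{thm:A} does not contain the results of \cite{Kr} on two-sided analytic functions. Theorem~\ref{thm:B} shows that any result for two-sided $f$ needs some further assumption. I do not know whether linearity is enough when the variables are Bernoulli, nor what happens if $f$ depends on a half-space.

Theorem~\ref{thm:B} concerns the dynamics, and I do not determine the spectral type of that example. H\"older continuity of $\mathcal N$ in Theorem~\ref{thm:A} is also left open. The numerical exponents have not been optimized.

\section{The multi-scale scheme}\label{sec:scheme}

Up to Section~\ref{sec:loc} we assume the hypotheses of Theorem~\ref{thm:A}. Write $V=V_\omega$ and $V^z=V_{\omega^z}$. Let $\cG(\Xi)$ be generated by the pairs $(\omega_n,\omega'_n)$, $n\in\Xi$. For events depending only on $\omega$, conditioning on $\cG(\Xi)$ or on $\cF(\Xi)$ is the same. Bounds on conditional probabilities are meant almost surely. Hypothesis~\ref{hyp}(i), applied to intersections with events in $\cF(\Xi)$, gives
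\be\label{eq:flip}
 \PP(\omega^z\in\cE\mid\cG(\Xi))\le A\,\PP(\cE\mid\cF(\Xi)),\qquad z\notin\Xi.
\ee
Resampling the sites of a finite set $B$ one by one shows in the same way that the conditional law of $\omega|_B$ given $\cF(B^c)$ lies between $A^{-\#B}\mu^{\otimes B}$ and $A^{\#B}\mu^{\otimes B}$.

\begin{lemma}\label{lem:normal}
 After rescaling $f$, translating the potential, and changing it on a null set, we have $|f|\le1$, and there are a linear form $h$, a unit vector $\nu\in\Z^d$, constants $c,\delta_0\in(0,1)$, and an integer $R_0\geq1$ with these properties.
 \begin{enumerate}
  \item $|h(x)|\le|x|$, $h(\nu)=1$, and $h(\nu+\nu')\ge c$ for all unit vectors $\nu'\ne-\nu$.
  \item $V(y)$ is a function of the $\omega_z$ with $h(y-z)\ge c|y-z|$.
  \item $\PP\big(|V^z(z)-V(z)|\ge\delta_0\mid\cG(B_{R_0}(z)^c)\big)\ge\delta_0$.
  \item For arbitrarily large integers $L_0$ there is $\delta\in(0,\delta_0]$ such that for all $y$ and $E$
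  $$\PP\big(|V(y)-E|\le\delta\mid\cF(B_{L_0}(y)^c)\big)\le2L_0^{-4000d^3}.$$
 \end{enumerate}
\end{lemma}

\begin{proof}
For the moment give $\omega$ the law $\mu^{\otimes\Z^d}$, and call $n$ essential if $f(\omega^n)\neq f(\omega)$ with positive probability. Resampling finitely many inessential coordinates almost surely does not change $f$. Since $\var_rf\to0$, neither does resampling all of them. So $f$ equals almost surely its average $\tilde f$ over the inessential coordinates. We have $\var_r\tilde f\le\var_rf$, and under $\PP$ the law of $\omega|_{B_r}$ is absolutely continuous with respect to $\mu^{\otimes B_r}$. Hence $|f-\tilde f|\le2\var_rf$ holds $\PP$-almost surely for every $r$, and we may replace $f$ by $\tilde f$. By \eqref{eq:atoms} the set $S_0\subseteq S$ of essential coordinates is not empty.

Perturb $\xi$ so that its coefficients are rationally independent and $\xi(n)\ge|n|/2-C$ on $S$. Then $\xi$ has a unique minimizer $n_0$ in $S_0$, and $\xi(n-n_0)\ge c'|n-n_0|$ on $S_0$ for some $c'>0$. Translating the potential, we arrange $n_0=0$. Let $h$ be $-\xi$ divided by the largest modulus of its coefficients. These moduli are distinct, so (i) and (ii) hold for small $c$. Property (iv) is \eqref{eq:atoms} with $L_0=r+|n_0|$.

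As $0$ is essential, for some $\eps>0$ the event $|f(\omega^0)-f(\omega)|\ge3\eps$ has positive product measure. Choose $R_0$ with $\var_{R_0}f\le\eps$. Then there is a set of values of $(\omega|_{B_{R_0}},\omega_0')$ of positive product measure on which $|f(\omega^0)-f(\omega)|\ge\eps$ whatever the other coordinates are. Its conditional probability is bounded below, which gives (iii).
\end{proof}

We think of $h$ as a height. By (ii), a variable acts only on a cone above its own site.

The constants are chosen in the following order. First $L_0$ as in (iv) is taken large in terms of $d,A,c,\delta_0,R_0$. This fixes $\delta$ and
$$
 \sigma=L_0^{-2},\qquad\gamma=1-2\sigma\geq\tfrac{9}{10},\qquad\theta=c/10.
$$
Then $\lam$ is taken large in terms of all these. No requirement on $L_0$ or $\lam$ will depend on the scale or the energy. We divide the operator by $\lam$ and work with
$$
 D=\lam^{-1}\Delta+V-E,\qquad|E|\le2,
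$$
so $\|D\|\le4$. Up to Section~\ref{sec:loc}, functions on $\Z^d$ are real valued.

\begin{definition}\label{def:good}
 A site $x$ is $r$-good, for the potential $V$ and the energy $E$, if every $u:\Z^d\to\R$ obeys
 \be\label{eq:good}
  |u(x)|\le\lam^{\sqrt r}\max_{B_r(x)}|Du|+\lam^{-\gamma r-\sigma}\max_{B_r(x)}|u|.
 \ee
 It is almost $r$-good if this holds with $\sigma/2$ in place of $\sigma$. The scale $r$ is controlled if for all $x$ and $|E|\le2$
 $$\PP\big(x\text{ is not $r$-good}\mid\cF(B_{2r}(x)^c)\big)\le r^{-60d^2}.$$
\end{definition}

Being $r$-good is a closed condition on the restriction of $V$ to $B_r(x)$. It involves no boundary condition.

\begin{proposition}\label{prop:initial}
 All scales $L_0\le r<L_0^{50d}$ are controlled.
\end{proposition}

This is proved in Appendix~\ref{app:initial}. The induction step is

\begin{theorem}\label{thm:step}
 Let $L\ge L_0^{50d}$ and $\ell=\lfloor L^{1/(50d)}\rfloor$. Assume that all scales in $[L_0,\ell^2]$ are controlled. Then for all $x$ and $|E|\le2$
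 \be\label{eq:single}
  \PP\big(x\text{ is not $L$-good}\mid\cF(B_{2L}(x)^c)\big)\le\exp(-L^{1/(50d)}).
 \ee
\end{theorem}

The right side is less than $L^{-60d^2}$, and $\ell^2<L$. So induction on $L$ gives

\begin{corollary}\label{cor:single}
 The bound \eqref{eq:single} holds for all $L\ge L_0^{50d}$.
\end{corollary}

\section{Probabilistic estimates}\label{sec:prob}

The next lemma takes the place of independence. It is the reason why no decay of correlations is needed.

\begin{lemma}\label{lem:product}
 \begin{enumerate}
 \item If $h(x)\le h(y)$ and $|x-y|>4R/c$, then the restrictions of $V$ and of all $V^z$ to $B_R(x)$ are $\cG(B_R(y)^c)$-measurable.
 \item Let $y_1,\dots,y_m$ have mutual distances greater than $4R/c$. Let $\cE_i$ be determined by the restrictions of $V$ and the $V^z$ to $B_R(y_i)$, and assume $\PP(\cE_i\mid\cG(B_R(y_i)^c))\le q$. Then $\PP(\cE_1\cap\dots\cap\cE_m\mid\cG(\Xi))\le q^m$ for every set $\Xi$ which misses these balls.
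 \end{enumerate}
\end{lemma}

\begin{proof}
If the potential at $x'\in B_R(x)$ depends on a variable at $n\in B_R(y)$, then $c|x'-n|\le h(x'-n)\le2R$. This forces $|x-y|\le2R+2R/c$, and (i) follows. For (ii), order the points by height. By (i), the events $\cE_1,\dots,\cE_{m-1}$ lie in $\cG(B_R(y_m)^c)$. Condition on this $\sigma$-algebra and use induction.
\end{proof}

\section{Obtaining exponential decay}\label{sec:decay}

This section is deterministic. Let $\ell\ge L_0$ and $g=\gamma+\sigma/(2\ell)\in[\frac9{10},1]$.

\begin{lemma}\label{lem:decay}
 Let $\Xi$ be a finite set of almost $\ell$-good sites, and let $|Du|\le F$ within distance $\ell$ of $\Xi$. Then for $y\in\Xi$
 $$
  |u(y)|\le2\lam^{\sqrt\ell}F+\max\big\{\lam^{-g|x-y|}|u(x)|:\ x\notin\Xi,\ \dist(x,\Xi)\le\ell\big\}.
 $$
\end{lemma}

\begin{proof}
Apply the defining inequality at $y$, move to a point of $B_\ell(y)$ where $|u|$ is largest, and repeat while in $\Xi$. Each move has length at most $\ell$ and gains a factor $\lam^{-g\ell}\le\frac12$. If we never leave $\Xi$, the remainder tends to zero.
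\end{proof}

\begin{lemma}\label{lem:cross}
 Let $1\le K\le\ell^2\le T$ be integers. Assume that all sites of $B_L(x)$ outside $K$ balls of radius $\ell^2$ are almost $\ell$-good, and that
 \be\label{eq:apriori}
  \|u\|_\infty\le\lam^T\|Du\|_\infty\quad\text{for all $u$ supported in }B_L(x).
 \ee
 Then every $u:\Z^d\to\R$ obeys
 $$
  |u(x)|\le\lam^{2T}\max_{B_L(x)}|Du|+\lam^{-g(L-23KT)}\max_{B_L(x)}|u|.
 $$
\end{lemma}

\begin{proof}
Put $F=\max_{B_L(x)}|Du|$ and $M(s)=\max_{B_s(x)}|u|$. Let $0\le a\le b\le L$ be integers such that $b-a\ge10T$ and all $y$ with $a\le|y-x|\le b$ are almost $\ell$-good. Set $s=a+4T$. By Lemma~\ref{lem:decay} for $\Xi=\{a\le|y-x|\le b-\ell\}$, on the spheres of radii $s$ and $s+1$ we have
$$
 |u|\le2\lam^{\sqrt\ell}F+\lam^{-2T}M(a)+\lam^{-g(b-a-5T)}M(b).
$$
The function $D(u\chi_{B_s(x)})$ is bounded by $F$ plus this quantity. So \eqref{eq:apriori} gives, after absorbing the term with $M(a)$,
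$$
 M(a)\le6\lam^{T+\sqrt\ell}F+\lam^{-g(b-a-10T)}M(b).
$$
The radii in $[0,L]$ not met by the $K$ balls form at most $K+1$ intervals of total length at least $L-3KT$. Use the last inequality on those of length at least $10T$, and the monotonicity of $M$ elsewhere. The claim follows because $6(K+1)\lam^{T+\sqrt\ell}\le\lam^{2T}$.
\end{proof}

It remains to prove \eqref{eq:apriori} with high probability.

\section{Counting resonances}\label{sec:count}

In Sections~\ref{sec:count} to~\ref{sec:step} we assume the hypotheses of Theorem~\ref{thm:step}, fix $E$, and take $x=0$. The functions $u,v,w$ are supported in $\Lambda=B_L$, while $Du$ is regarded as a function on $\Z^d$. As $L_0$ is large, $\#B_{L+1}\le\lam^{\sqrt\ell}$. Put
$$
 \eta=\lam^{-3\ell^{6d+13}}.
$$
For a height $t\in\R$ define $\|u\|_t^2=\sum_{h(y)\ge t}u(y)^2$ and
\be
 q_t(u)^2=\|Du\|_t^2+\eta^{-2}\sum_{h(y)<t}(Du)(y)^2+\eta^2\|u\|^2.
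\ee
Then $q_t$ is a Hilbert space norm, it is nondecreasing in $t$, and $\|Du\|\le q_t(u)$. If $u$ is supported in $\{h\ge t+1\}$, then $q_t(u)\le5\|u\|$.

\begin{definition}
 Let $X_t$ be the space of functions supported in $\Lambda\cap\{h<t+\ell^2\}$. The number of resonances $N_t$ is the largest dimension of a subspace of $X_t$ on which $q_t\le\lam^{-2\ell}\|\cdot\|_t$. We write $t'=t+\ell^6$, and call the step from $t$ to $t'$ clean if all $y\in\Lambda$ with $t\le h(y)<t'+\ell^2$ are $\ell$-good.
\end{definition}

The restriction of $q_t$ to $X_t$, and hence $N_t$, depends only on the potential in $\{h<t+\ell^2\}$. Multiplication by the indicator function of this half-space is denoted by $\pi$.

\begin{lemma}\label{lem:Nbound}
 $N_t$ is at most the number of sites of $\Lambda$ which are not $\ell$-good.
\end{lemma}

\begin{proof}
Otherwise some $u\ne0$ vanishes at these sites and has $\|Du\|\le\lam^{-2\ell}\|u\|$. The maximum of $|u|$ is attained at a good site. So \eqref{eq:good} gives $\|u\|_\infty\le2\lam^{\sqrt\ell-2\ell}\|u\|$, which is impossible.
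\end{proof}

\begin{lemma}\label{lem:gap}
 Assume the step is clean. Let $U\subseteq X_{t'}$ be a subspace of dimension $N_{t'}$ on which $q_{t'}\le\lam^{-2\ell}\|\cdot\|_{t'}$.
 \begin{enumerate}
  \item For $u\in U$ and $h(y)\ge t$,
  $$q_t(u)\le\lam^{-\ell^6/2}\|u\|_t,\qquad|u(y)|\le\lam^{2\ell^2-\gamma(h(y)-t)}\|u\|_t.$$
  \item $N_{t'}\le N_t$. If $N_{t'}\ge1$, some $v\in X_t$ has $\|v\|_t=1$ and $q_t(v)\le\lam^{-\ell^2/3}$.
  \item If $N_{t'}=N_t$, then for each $v\in X_{t'}$ there is $u\in U$ with
  $$\|v-u\|_t\le2\lam^{4\ell}\big(q_t(v)+\lam^{-\ell^6/2}\|v\|_t\big).$$
 \end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:decay} to $v\in X_{t'}$ and
\be\label{eq:slab}
 \Xi=\{y\in\Lambda:\ t+\ell\le h(y)<t'+\ell^2\}.
\ee
A site outside $\Xi$ and within distance $\ell$ of it can carry $v$ only if its height is in $[t,t+\ell)$. Hence
\be\label{eq:point}
 |v(y)|\le2\lam^{\sqrt\ell}q_t(v)+\lam^{-\gamma(h(y)-t-\ell)}\|v\|_t,\qquad h(y)\ge t,
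\ee
and by summation
\be\label{eq:tail}
 \|v\|_s\le\lam^\ell q_t(v)+\lam^{2\ell-\gamma(s-t)}\|v\|_t,\qquad s\ge t.
\ee

(i) For $u\in U$ we obtain
$$
 q_t(u)\le q_{t'}(u)\le\lam^{-2\ell}\|u\|_{t'}\le\lam^{-\ell}q_t(u)+\lam^{-\gamma\ell^6}\|u\|_t.
$$
So $q_t(u)\le2\lam^{-\gamma\ell^6}\|u\|_t$. Insert this in \eqref{eq:point}, and use that $h(y)-t<\ell^6+\ell^2$ on the support of $u$.

(ii) By \eqref{eq:tail} with $s=t+\ell^2$,
\be\label{eq:trunc}
 \|v-\pi v\|\le\lam^\ell q_t(v)+\lam^{-\ell^2/2}\|v\|_t,\qquad q_t(\pi v)\le q_t(v)+5\|v-\pi v\|.
\ee
Thus $q_t(v)\le\lam^{-4\ell}\|v\|_t$ implies $\|\pi v\|_t\ge\frac12\|v\|_t$ and $q_t(\pi v)\le\lam^{-2\ell}\|\pi v\|_t$. As $q_t$ is a norm, it also implies $\|v\|_t>0$ unless $v=0$. Consequently
\be\label{eq:dim}
 \text{a subspace of $X_{t'}$ on which $q_t\le\lam^{-4\ell}\|\cdot\|_t$ has dimension at most $N_t$.}
\ee
By (i) this applies to $U$. For the second assertion take $0\neq u\in U$ and $v=\pi u/\|\pi u\|_t$, and use (i) and \eqref{eq:trunc}.

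(iii) Let $u$ be the orthogonal projection of $v$ onto $U$ for the inner product belonging to $\|\cdot\|_t$, and let $w=v-u$. If $q_t(w)<\frac12\lam^{-4\ell}\|w\|_t$, then by orthogonality and (i) the space $U+\R w$ violates \eqref{eq:dim}. So $\|w\|_t\le2\lam^{4\ell}(q_t(v)+q_t(u))$, and we conclude by (i) and $\|u\|_t\le\|v\|_t$.
\end{proof}

The definition of $Du$ at $y+\nu$ can be rewritten as
\be\label{eq:cone}
 u(y)=\lam Du(y+\nu)-\lam(V(y+\nu)-E)u(y+\nu)-\sum_{\nu'\ne-\nu}u(y+\nu+\nu').
\ee
All sites on the right are higher than $y$ by at least $c$.

\begin{lemma}\label{lem:transfer}
 Let $\|u\|=1$ and $\|Du\|\le\eta^2$. Then
 $$\|u\|_t\le a\,(\|u\|_{t'}+\lam^{4\ell}\eta)$$
 holds with $a=\lam^{\ell^7}$. If the step is clean and $N_t=0$, it holds with $a=1+1/L$.
\end{lemma}

\begin{proof}
By \eqref{eq:cone}, $\|u\|_s+\|Du\|\le5\lam(\|u\|_{s+c}+\|Du\|)$ for every $s$. Iterating $\lceil\ell^6/c\rceil$ times gives the first claim.

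For the second, let $b$ be the norm of the restriction of $u$ to $\{t+\ell^2-1\le h<t'\}$. Lemma~\ref{lem:decay} for the set \eqref{eq:slab} gives $b\le\lam^\ell\eta+\lam^{-\ell^2/2}\|u\|_t$. The function $D\pi u-\pi Du$ is supported in $\{h\ge t\}$ and has norm at most $b$. Hence $q_t(\pi u)\le q_t(u)+b\le2\eta+b$. Since $N_t=0$, we have $\|\pi u\|_t\le\lam^{2\ell}q_t(\pi u)$. Therefore
$$
 \|u\|_t\le\|\pi u\|_t+b+\|u\|_{t'}\le\|u\|_{t'}+\lam^{4\ell}\eta+2\lam^{2\ell-\ell^2/2}\|u\|_t,
$$
and we absorb the last term.
\end{proof}

\section{A first passage estimate}\label{sec:passage}

Fix a height $t$ and a site $x_0\in\Lambda$ with $h(x_0)\ge t$. The past at height $t$ is the $\sigma$-algebra
$$
 \cP_t=\cF\big(\{h<t+2\ell^2\}\cup B_{2L}^c\big).
$$
Let $W=B_{\ell^5}(x_0)$. A site of $W$ is \emph{deep} if its height is at least $t+\ell^3$. For a deep site $y$, the ball $B_{4\ell^2}(y)$ contains none of the variables generating $\cP_t$.

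\begin{definition}\label{def:active}
 A deep site $z$ is active if
 \begin{enumerate}
  \item $|V^z(z)-V(z)|\ge\delta$;
  \item $|V-E|\ge\delta$ and $|V^z-E|\ge\delta$ on $B_{L_0}(z)$;
  \item every $y$ with $L_0<|y-z|\le\ell^2$ is $|y-z|$-good for $V^z$.
 \end{enumerate}
 A move from $y$ to $y+\nu$ is free if $y\in W$ and $y$ is not active. Every other nearest neighbor move costs $1$. We denote by $\rho(y)$ the least cost of a path from $x_0$ to $y$.
\end{definition}

Active sites may have small density. Nevertheless, a cheap path consists mostly of long straight segments, and so it cannot avoid them.

\begin{proposition}\label{prop:passage}
 With conditional probability at least $\frac12$ given $\cP_t$,
 \be\label{eq:passage}
  \rho(y)\ge\frac{|y-x_0|}{4L_0}-\ell^3\qquad\text{for all }y\in\Z^d.
 \ee
\end{proposition}

\begin{proof}
For deep $y$ let $I(y)=\{y+j\nu:0\le j<L_0\}$. Let $\cE_{L_0}(y)$ be the event that condition (i) of Definition~\ref{def:active} fails for all $z\in I(y)$, or that (ii) fails for some $z\in I(y)$. For $L_0<r\le\ell^2$, let $\cE_r(y)$ be the event that for some $z\in I(y)$ a site at distance $r$ from $z$ is not $r$-good for $V^z$. If $I(y)\subseteq W$ contains no active site, one of these events occurs.

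The event $\cE_r(y)$ is determined by the potentials on $B_{4r}(y)$, and
\be\label{eq:defect}
 \PP\big(\cE_r(y)\mid\cG(B_{4r}(y)^c)\big)\le r^{-50d^2}.
\ee
Indeed, for $r>L_0$ the scale $r$ is controlled, so \eqref{eq:flip} gives the bound $AL_0(3r)^dr^{-60d^2}$. For $r=L_0$, the first alternative is exponentially unlikely in $L_0$ by Lemmas~\ref{lem:normal}(iii) and~\ref{lem:product}. The second is bounded using Lemma~\ref{lem:normal}(iv) and \eqref{eq:flip}.

Suppose that for some $r$ and some self-avoiding path $x_0=y_0,y_1,\dots,y_n$, more than $n/r^2$ of the sites $y_0,\dots,y_{n-1}$ are deep and satisfy $\cE_r$. A ball of radius $16r/c$ has at most $r^{d+1}$ sites. So we can select $m=\lceil n/r^{d+3}\rceil$ of them with mutual distances greater than $16r/c$. Listed along the path as $z_1,\dots,z_m$, and with $z_0=x_0$, they satisfy $\sum_i|z_i-z_{i-1}|\le mr^{d+3}$. The number of such sequences is at most
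$$
 \E^m\Big(\sum_{y\in\Z^d}\E^{-|y|/r^{d+3}}\Big)^m\le r^{5d^2m}.
$$
By \eqref{eq:defect} and Lemma~\ref{lem:product}, all this happens with conditional probability at most $\sum_{r\ge L_0}\sum_{m\ge1}r^{-45d^2m}\le\frac12$.

Assume that it does not happen. Take a self-avoiding path from $x_0$ with $n$ moves and cost $P$. For all but at most $L_0(P+1)$ indices $i<n$, the $L_0$ moves starting from $y_i$ exist and are free. Consider such an index. If $y_i$ is deep, some $\cE_r(y_i)$ occurs, so this case arises at most $n\sum_{r\ge L_0}r^{-2}\le n/2$ times. If $y_i$ is not deep, the move raises the function $\min(h,t+\ell^3+1)$ by $1$. Along the path this function starts at a value $\geq t$, does not decrease at free moves, and decreases by at most $1$ at other moves. So this case arises at most $\ell^3+1+P$ times. Altogether
$$
 n/2\le(L_0+1)(P+1)+\ell^3,
$$
which implies \eqref{eq:passage}.
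\end{proof}

\section{Removing a resonance}\label{sec:remove}

Let $\cA_t$ be the set of configurations for which the step from $t$ to $t'$ is clean and $N_{t'}=N_t\ge1$. The following proposition is the core of the paper.

\begin{proposition}\label{prop:remove}
 $\PP(\cA_t^c\mid\cP_t)\ge\ell^{-5d-1}$.
\end{proposition}

\begin{proof}
Let $x_0$ be the first site of $\Lambda\cap\{h\ge t\}$, in a fixed order, for which there is $v\in X_t$ with
\be\label{eq:x0}
 \|v\|_t=1,\qquad q_t(v)\le\lam^{-\ell^2/3},\qquad|v(x_0)|\ge(\#\Lambda)^{-1/2}.
\ee
This choice is $\cP_t$-measurable, and $h(x_0)<t+\ell^2$. If there is no such site, then $\omega\notin\cA_t$ by Lemma~\ref{lem:gap}(ii), and there is nothing to prove. Define $W$ and $\rho$ as in Section~\ref{sec:passage}. We will show:
\begin{quote}
 If \eqref{eq:passage} holds, then $\omega\notin\cA_t$, or $\omega^z\notin\cA_t$ for some deep $z$.
\end{quote}
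By Proposition~\ref{prop:passage} and \eqref{eq:flip} this yields $\frac12\le(1+A\,\#W)\,\PP(\cA_t^c\mid\cP_t)$, which suffices. So assume that \eqref{eq:passage} holds, and that $\omega$ and all these $\omega^z$ lie in $\cA_t$.

\medskip
\emph{Step 1: choice of the site.} Apply Lemma~\ref{lem:gap}(iii) to the function $v$ in \eqref{eq:x0}. It gives $u\in U$ with $\|u-v\|_t\le\lam^{-\ell}$. After normalizing we have $\|u\|_t=1$ and $|u(x_0)|\ge\lam^{-\ell}$. Let $z$ maximize
$$
 \Psi(y)=\log_\lam|u(y)|+(1+\sigma)(h(y)-t)-\theta\rho(y)
$$
over the sites with $h(y)\ge t$ and $u(y)\ne0$. We have $\Psi(x_0)\ge-\ell$. On the other hand $1+\sigma-\gamma=3\sigma\le\theta/(8L_0)$, so Lemma~\ref{lem:gap}(i) and \eqref{eq:passage} give
$$
 \Psi(y)\le3\ell^2+3\sigma|y-x_0|-\theta\rho(y)\le3\ell^2+\theta\ell^3-\frac{\theta|y-x_0|}{8L_0}.
$$
Hence $|z-x_0|\le16L_0\ell^3\le\ell^5/2$. In particular $z\in W$, and $\Psi(z)\ge-\ell$ shows that
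\be\label{eq:m}
 m:=|u(z)|\ge\lam^{-2\ell^5}.
\ee
Since $\rho(y)\le\rho(z)+|y-z|$, maximality gives
\be\label{eq:contact}
 |u(y)|\le m\,\lam^{-h(y-z)+\theta|y-z|}\qquad\text{whenever }h(y)\ge h(z).
\ee

We claim that $z$ is active. By \eqref{eq:cone}, \eqref{eq:contact}, and $\|Du\|\le\lam^{-\ell^6/2}$,
$$
 m\le\lam^{1-\ell^6/2}+3\lam|u(z+\nu)|+2d\lam^{-c+2\theta}m.
$$
With \eqref{eq:m} this gives $|u(z+\nu)|\ge m/(6\lam)$. If $z$ were not active, then $\rho(z+\nu)\le\rho(z)$, and so $\Psi(z+\nu)-\Psi(z)\ge\sigma-\log_\lam6>0$. This is impossible.

\medskip
\emph{Step 2: the second solution.} Let $D'$ and $q_t'$ be defined with the potential $V^z$, and put $Y=V^z-V$. By Lemma~\ref{lem:normal}(ii), $Y$ vanishes unless $h(y-z)\ge c|y-z|$. So \eqref{eq:contact} yields
\be\label{eq:shadow}
 |Y(y)u(y)|\le2m\,\lam^{-(c-\theta)|y-z|}\qquad\text{for all }y.
\ee
In particular $q_t'(u)\le q_t(u)+\|Yu\|\le3m$. The site $z$ is deep, so $\omega^z\in\cA_t$. Lemma~\ref{lem:gap}(iii) and (i) for $\omega^z$ provide $u'=u+w$ with
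\be\label{eq:uprime}
 \|w\|_t\le8\lam^{4\ell}m,\qquad\|u'\|_t\le\lam^{5\ell},\qquad q_t'(u')\le\lam^{5\ell-\ell^6/2}.
\ee
From $D'w=D'u'-Du-Yu$ we get $\|D'w\|_\infty\le3m$.

Let $M$ be the maximum of $\lam^{-\theta|y-z|}|w(y)|$ over $h(y)\ge t$. Let it be attained at $y$, and put $r=|y-z|$. There are three cases.

If $r>\ell^2$, then $M\le m$ by \eqref{eq:uprime}.

If $L_0<r\le\ell^2$, then $y$ is $r$-good for $V^z$, and $B_r(y)\subseteq B_{2r}(z)\subseteq\{h\ge t\}$. So \eqref{eq:good} gives $M\le3m\lam^{\sqrt r-\theta r}+\lam^{-(\gamma-\theta)r}M$, and hence $M\le6m$.

If $r\le L_0$, then $|V^z(y)-E|\ge\delta$. The equation for $w$ at $y$ gives $\delta M\le3m+2d\lam^{\theta-1}M$.

In all cases $M\le6m/\delta$, that is,
\be\label{eq:w}
 |w(y)|\le6\delta^{-1}m\,\lam^{\theta|y-z|}\qquad\text{for }h(y)\ge t.
\ee
Comparing the equations for $u$ and $u'$ at $z$, we find
$$
 (V^z(z)-E)u'(z)=(V(z)-E)u(z)+D'u'(z)-Du(z)-\lam^{-1}\Delta w(z).
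$$
The first term on the right has modulus at least $\delta m$. By \eqref{eq:m}, \eqref{eq:uprime}, and \eqref{eq:w}, the others add up to at most $\delta m/2$. Thus $|u'(z)|\ge\delta m/6$.

\medskip
\emph{Step 3: Green's identity.} As the operators are symmetric,
$$
 \sum_yY(y)u(y)u'(y)=\spr{u}{D'u'}-\spr{Du}{u'}.
$$
On the left, the term $y=z$ has modulus at least $\delta^2m^2/6$. By \eqref{eq:shadow}, \eqref{eq:contact}, and \eqref{eq:w}, the other terms contribute at most
$$
 14\delta^{-1}m^2\sum_{y\ne0}\lam^{-(c-2\theta)|y|}\le\delta^2m^2/12.
$$
So the left side has modulus at least $\delta^2\lam^{-4\ell^5}/12$. On the right we split the sums at height $t$. Below this height the weights $\eta^{-2}$ and $\eta^2$ in the definition of $q_t$ cancel, and we obtain the upper bound
$$
 \|u\|_t\,q_t'(u')+q_t(u)\|u'\|_t+2q_t(u)q_t'(u')\le4\lam^{5\ell-\ell^6/2}.
$$
The two bounds are incompatible.
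\end{proof}

\section{Proof of Theorem~\ref{thm:step}}\label{sec:step}

All probabilities in this section are conditional on $\cF(B_{2L}^c)$. The scale $\ell$ is controlled. By Lemma~\ref{lem:product}, the probability that $\Lambda$ contains $\ell+1$ sites which are not $\ell$-good and have mutual distances greater than $8\ell/c$ is at most
$$
 (\#\Lambda\cdot\ell^{-60d^2})^{\ell+1}\le\E^{-2\ell}.
$$
Outside this event,
\be\label{eq:cover}
 \text{the sites of $\Lambda$ which are not $\ell$-good lie in $\ell$ balls of radius $8\ell/c$.}
\ee

Let $t_j=-L+j\ell^6$, and let $J\le L$ be the first index with $t_J>L$. Call $j<J$ a \emph{trial} if $N_{t_j}\ge1$, and a \emph{success} if moreover $\omega\notin\cA_{t_j}$. The first property is $\cP_{t_j}$-measurable and the second is $\cP_{t_{j+1}}$-measurable. Let $n_{\rm tr}$ and $n_{\rm s}$ be the numbers of trials and successes, and put $p=\ell^{-5d-1}$. By Proposition~\ref{prop:remove} and successive conditioning, $2^{-n_{\rm s}}\exp(p\,n_{\rm tr}/2)$ has expectation at most $1$. Hence
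\be\label{eq:trials}
 \PP\big(n_{\rm s}\le\ell^{d+4},\ n_{\rm tr}\ge\ell^{6d+6}\big)\le2^{\ell^{d+4}}\exp(-\ell^{d+5}/2)\le\E^{-2\ell}.
\ee

Assume \eqref{eq:cover}, and that the event in \eqref{eq:trials} does not occur. Then at most $2\ell$ steps are not clean, and $N_{t_j}\le\ell^{d+2}$ for all $j$ by Lemma~\ref{lem:Nbound}. By Lemma~\ref{lem:gap}(ii), $N_{t_j}$ does not increase at a clean step, and it decreases at a clean success. So
$$
 n_{\rm s}\le2\ell+(2\ell+1)\ell^{d+2}\le\ell^{d+4},
$$
and therefore $n_{\rm tr}<\ell^{6d+6}$. Thus all but at most $2\ell^{6d+6}$ steps are clean with $N_{t_j}=0$.

Suppose $\|u\|=1$ and $\|Du\|\le\eta^2$. We have $\|u\|_{t_0}=1$ and $\|u\|_{t_J}=0$. Applying Lemma~\ref{lem:transfer} to all steps gives
$$
 1\le J\,(1+1/L)^J\lam^{2\ell^{6d+13}}\lam^{4\ell}\eta<1.
$$
So no such $u$ exists, and \eqref{eq:apriori} holds with $T=\ell^{6d+14}$.

Now use Lemma~\ref{lem:cross} with $K=\ell$. Since $L\ge\ell^{50d}$ and $\sigma\ge\ell^{-2}$, we have $2T\le\sqrt L$ and
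$$
 g(L-23KT)\ge\gamma L+\frac{\sigma L}{2\ell}-23KT\ge\gamma L+\sigma.
$$
Hence $0$ is $L$-good. The excluded events have probability at most $2\E^{-2\ell}\le\exp(-L^{1/(50d)})$. \qed

\section{Anderson localization and dynamical localization}\label{sec:loc}

We now pass from one energy to all energies. As usual \cite{vDK89,GK}, two boxes are compared. Here their roles are fixed by their heights.

\begin{proposition}\label{prop:two}
 Let $|x-y|$ be large enough in terms of $\lam$, and put $L=\lfloor c|x-y|/9\rfloor$. With probability at least $1-\exp(-|x-y|^\kappa)$, for every $|E|\le2$ and every solution of $Du=0$,
 \be\label{eq:alt}
  |u(z)|\le\lam^{-L/2}\max_{B_L(z)}|u|\qquad\text{for $z=x$ or for $z=y$.}
 \ee
\end{proposition}

\begin{proof}
We may assume $h(x)\le h(y)$. Let $\ell=\lfloor L^{1/5}\rfloor$ and $q=\exp(-\ell^{1/(50d)})$. Choose a net of at most $5\lam^{2\ell}$ energies in $[-2,2]$ which comes within $\frac12\lam^{-2\ell}$ of every point of this interval. By \eqref{eq:good}, a site which is $\ell$-good at one energy is almost $\ell$-good at all energies within distance $\lam^{-2\ell}$.

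We exclude two events. The first is that, at some energy of the net, the sites of $B_L(x)$ which are not $\ell$-good cannot be covered by $\ell^2$ balls of radius $\ell^2$. By Corollary~\ref{cor:single} and Lemma~\ref{lem:product}, its probability is at most $5\lam^{2\ell}(q\,\#B_L)^{\ell^2}\le\E^{-\ell}$.

Let $\Sigma$ be the spectrum of the restriction of $\lam^{-1}H_{\lam,\omega}$ to $B_L(x)$. For each point of $\Sigma$ take the nearest energy of the net, the smaller one in case of a tie. These energies are $\cF(B_{2L}(y)^c)$-measurable by Lemma~\ref{lem:product}(i). The second event is that some site of $B_L(y)$ is not $\ell$-good at one of them. By Corollary~\ref{cor:single}, its probability is at most $q\,(\#B_L)^2$. The two probabilities add up to less than $\exp(-|x-y|^\kappa)$.

Now let $Du=0$. If $\dist(E,\Sigma)\ge(\#B_L)^{1/2}\lam^{-\ell^2}$, then \eqref{eq:apriori} holds with $T=\ell^2$, and Lemma~\ref{lem:cross} with $K=\ell^2$ gives \eqref{eq:alt} at $x$. Otherwise $E$ is within $\lam^{-2\ell}$ of one of the selected energies. Then all sites of $B_L(y)$ are almost $\ell$-good at $E$, and Lemma~\ref{lem:decay} for $\Xi=B_{L-\ell}(y)$ gives \eqref{eq:alt} at $y$.
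\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The spectrum of $\lam^{-1}H_{\lam,\omega}$ lies in $[-2,2]$. By Borel--Cantelli, almost surely for every $x$ the conclusion of Proposition~\ref{prop:two} holds for all but finitely many $y$. Let $u$ be a polynomially bounded solution with $u(x)\ne0$. For distant $y$, \eqref{eq:alt} fails at $x$, so it holds at $y$. Hence $|u(y)|\le C_u\lam^{-c|y|/20}$. The spectral measures of a bounded lattice Schr\"odinger operator are carried by the energies which have a nonzero polynomially bounded solution \cite[Proposition~7.4]{Ki}. All these energies are eigenvalues, so property (i) of Definition~\ref{def:loc} holds.

Let $\{\psi_j\}$ be an orthonormal basis of real eigenfunctions. By Cauchy--Schwarz, $\sum_j|\psi_j(n)\psi_j(n')|\le1$ for all $n,n'$. On the event of Proposition~\ref{prop:two} we therefore have
$$
 \sup_t|\spr{e_y}{\E^{-\I tH_{\lam,\omega}}e_x}|\le\sum_j|\psi_j(x)\psi_j(y)|\le2\,\#B_L\,\lam^{-L/2}.
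$$
Elsewhere the left side is at most $1$. This proves property (ii). Property (iii) is proved in Appendix~\ref{app:ids}.
\end{proof}

\section{A two-sided potential without dynamical localization}\label{sec:counter}

We prove Theorem~\ref{thm:B}. The potential is tuned on a sparse set so that, for each coupling $\lam_k$, there is a bounded solution at a nonrandom energy. Such critical energies are known to cause transport in one-dimensional polymer models \cite{DWP,JSS}. Reading off a potential from a prescribed solution is the idea behind the ground state transform.

Let $b>0$ be small in terms of $d$. For $k\ge1$ put
$$
 t_k=4^{-k},\qquad\eps_k=b\,t_k^2,\qquad\lam_k=1/\eps_k.
$$
Choose disjoint intervals $I_k\subseteq[0,\frac12)$ of length $2^{-k}\eps_k^2$. Call $x$ a \emph{$k$-marker} if $\omega_x\in I_k$ and $\omega_y\ge\frac12$ for $0<|y-x|\le2$. We look for functions $v,u_1,u_2,\dots$ on $\Z^d$ with
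\be\label{eq:system}
\begin{split}
 v(x)&=\begin{cases}t_k-\eps_k\Delta u_k(x),&x\text{ a $k$-marker},\\1+\omega_x,&x\text{ not a marker},\end{cases}\\
 u_k(x)&=\begin{cases}1,&x\text{ a $k$-marker},\\-\eps_k\Delta u_k(x)/(v(x)-t_k),&\text{otherwise}.\end{cases}
\end{split}
\ee
These equations imply
\be\label{eq:solution}
 (\Delta+\lam_kv)u_k=\lam_kt_ku_k\qquad\text{on }\Z^d.
\ee

\begin{proof}[Construction of $f$ and proof of (i)]
Consider the families $(v,u_1,u_2,\dots)$ with $|u_k|\le1$, with $|v-t_k|\le t_k/8$ at $k$-markers, and with $1\le v\le2$ at sites which are not markers. In the supremum distance they form a complete space of diameter at most $2$. For such a family, $|v(x)-t_k|\ge t_k/2$ unless $x$ is a $k$-marker. Hence the right side of \eqref{eq:system} maps the space into itself with Lipschitz constant at most $12db\le\frac12$. So there is a unique solution in this space. By uniqueness $v(x)=f(T_x\omega)$, where $f(\omega)=v(0)$.

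Start the iteration from the family in which the terms containing $\eps_k$ in \eqref{eq:system} are omitted. The $n$-th iterate at $0$ is a measurable function of $\omega|_{B_{n+2}}$, and it is within $2^{1-n}$ of the solution. Thus $f$ is measurable and $\var_rf\le16\cdot2^{-r}$.
\end{proof}

\begin{proof}[Proof of (ii)]
Let $J$ be an interval. The probability that $f\in J$ and $0$ is not a marker is at most $|J|$.

Now let $0$ be a $k$-marker, fix a neighbor $y_0$ of $0$, and change $\omega_{y_0}$ within $[\frac12,1]$ by an amount $s$. The markers stay the same, and by contraction the solution changes by at most $2|s|$. At the sites $0<|x|\le2$ we have $v(x)-t_k\in[\frac34,2]$. So there $u_k(x)=O(\eps_k)$, and $u_k(x)$ changes by $O(\eps_k|s|)$, with constants depending only on $d$. For $|y|=1$ it follows that $\Delta u_k(y)=1+O(\eps_k)$, with a change of $O(\eps_k|s|)$. The denominator $v(y)-t_k$ changes by $s$ if $y=y_0$, and does not change otherwise. Hence $\Delta u_k(0)$ changes by at least $\eps_k|s|/4-O(\eps_k^2|s|)$ in modulus, and $f$ by at least $\eps_k^2|s|/5$.

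Integrating first over $\omega_{y_0}$, we see that the probability that $f\in J$ and $0$ is a $k$-marker is at most $|I_k|\cdot5|J|/\eps_k^2=5\cdot2^{-k}|J|$. Summing gives $\PP(f\in J)\le6|J|$.
\end{proof}

\begin{proof}[Proof of (iii)]
Write $H=\Delta+\lam_kv$ and $E=\lam_kt_k$. The integrated density of states of a bounded ergodic Schr\"odinger operator on $\Z^d$ is continuous \cite{CS,DeS}. So almost surely $E$ is not an eigenvalue of $H$. Almost surely there is also a $k$-marker $x$.

Let $a_n(t)=\E^{\I tE}\spr{e_n}{\E^{-\I tH}e_x}$. The matrix $H$ is symmetric and bounded on $\ell^\infty$. Expanding the exponential, we deduce from \eqref{eq:solution} that
$$
 \sum_na_n(t)u_k(n)=u_k(x)=1\qquad\text{for all }t.
$$
Suppose \eqref{eq:moment} holds for some $p>d$. By Cauchy--Schwarz there is $R$ such that $\sum_{|n|>R}|a_n(t)|\le\frac12$ for all $t$. Then $\operatorname{Re}\sum_{|n|\le R}a_n(t)u_k(n)\ge\frac12$ for all $t$. But $E$ is not an eigenvalue, so the average of each $a_n$ over $[0,T]$ tends to $0$ as $T\to\infty$. This is a contradiction.
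\end{proof}

\appendix

\section{The initial scales}\label{app:initial}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
By Lemma~\ref{lem:normal}(iv), the conditional probability that $|V-E|\le\delta$ somewhere in $B_r(x)$ is at most $2(3r)^dL_0^{-4000d^3}$. For $r<L_0^{50d}$ this is less than $r^{-60d^2}$. Outside this event, every $y\in B_r(x)$ obeys
$$
 |u(y)|\le\delta^{-1}|Du(y)|+\frac{2d}{\delta\lam}\max_{B_1(y)}|u|.
$$
We may assume $2d/\delta\le\lam^\sigma$. Iterating $r$ times from $x$ gives
$$
 |u(x)|\le2\delta^{-1}\max_{B_r(x)}|Du|+\lam^{-(1-\sigma)r}\max_{B_r(x)}|u|,
$$
which implies \eqref{eq:good}.
\end{proof}

\section{The integrated density of states}\label{app:ids}

We prove property (iii) of Definition~\ref{def:loc}. We may assume that $\eps$ is small, and that the interval $I$ of length $2\eps$ in question contains a point $\lam E$ with $|E|\le2$. Let $u=\chi_I(H_{\lam,\omega})e_0$. Then $\|u\|\le1$ and $\|Du\|\le\eps$. Take $r=\lfloor\log_\lam(1/\eps)\rfloor$. If $0$ is $r$-good, then $u(0)\le\lam^{\sqrt r-r}+\lam^{-\gamma r}$. By Corollary~\ref{cor:single},
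$$
 \EE\,u(0)\le\lam^{\sqrt r-r}+\lam^{-\gamma r}+\exp(-r^{1/(50d)})\le C\exp(-|\log\eps|^\kappa).
$$
The left side is the mass that $d\mathcal N$ gives to $I$.

\section{The examples}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Both functions are one-sided and have $\var_rf\to0$. Hypothesis~\ref{hyp}(i) holds with $\mu$ uniform on $\{0,1\}$ and $A=1/(2a)$. Given all other coordinates, a prescribed pattern on $k$ sites has conditional probability at most $(1-a)^k$. It remains to check \eqref{eq:atoms}.

For \eqref{eq:doubling}, fix all coordinates except the first $r$ digits. Then $f=g((i+s)/2^r)$, where $s\in[0,1]$ is fixed and $0\le i<2^r$ encodes these digits. There is $\delta>0$ such that, for all $s$ and $E$, at most $M$ values of $i$ give $|f-E|\le\delta$. Otherwise, by compactness, $g$ would take some value at $M+1$ distinct points. So the left side of \eqref{eq:atoms} is at most $M(1-a)^r$.

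For \eqref{eq:alloy}, fix all coordinates except those at $n^{(1)},\dots,n^{(k)}$, where $k=\lfloor r/M\rfloor$. Different patterns on these sites give values of $f$ which differ by at least $|\varphi(n^{(k)})|$. For $\delta<\frac12|\varphi(n^{(k)})|$ the left side of \eqref{eq:atoms} is thus at most $(1-a)^k$. In both cases Theorem~\ref{thm:A} applies.
\end{proof}

\end{document}
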